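\documentclass[11pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Kil}{\mathcal{B}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\hf}{\mathfrak{h}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\rf}{\mathfrak{r}}
\newcommand{\sfr}{\mathfrak{s}}
\newcommand{\uf}{\mathfrak{u}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spn}{span}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
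\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}

\title{Uniform Weyl estimates on Lie groups and homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Weyl asymptotic formulas for hypoelliptic operators describe a high energy limit, and the energy at which they become accurate depends on the operator. In this paper, we prove a two-sided Weyl estimate valid at every energy, with constants depending only on the dimension, for all invariant Laplacians and sub-Laplacians on compact homogeneous spaces and on connected Lie groups of polynomial growth. On an arbitrary locally homogeneous space, it holds above a multiple of the square of the volume entropy $h$.

The estimate comes from a volume comparison theorem with no curvature assumption. In dimension $n$, concentric balls of radii $r\leqslant R$ satisfy
$V(R)\leqslant C_n(R/r)^{1+n(n-1)/2}e^{C_nhR}V(r)$, and the exponent is optimal. The special case of compact groups proves the uniform doubling conjecture of Eldredge, Gordina and Saloff-Coste. The method combines trace identities for the adjoint representation with an induction in which, at larger and larger scales, the space either loses dimensions or gains isometries.
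\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The starting point of this paper is the Weyl asymptotic formula of Liu, McDonald, Sukochev and Zanin \cite{LMSZ} for uniformly Rockland operators on graded Lie groups, which extends work on $\R^d$ \cite{BS} and on stratified groups \cite{MSZ}. That formula identifies a limit as the index of a singular value tends to infinity. Here, we ask what is true at a given index, when the invariant metric is allowed to degenerate arbitrarily and the group need not be nilpotent.

For second order operators, we answer this question up to constants depending only on the dimension. The density of states below $\lambda$ is comparable to the reciprocal of the volume of a ball of radius $\lambda^{-1/2}$, and exponential volume growth is the only obstruction (Theorem \ref{weyl theorem}). The geometric statement behind this is an inequality of Bishop--Gromov type for all locally homogeneous spaces, in which volume entropy takes the place of Ricci curvature (Theorem \ref{volume theorem}).

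\subsection{History of uniform Weyl-type estimates}
Let $P\geqslant0$ be a uniformly Rockland operator of order $2$ on a graded group $G$ of homogeneous dimension $d_{\hom}$. For $f\in C_c^\infty(G)$, the main theorem of \cite{LMSZ} gives
\begin{equation}\label{lmsz formula}
\lim_{k\to\infty}k\,\mu\big(k,M_f(1+P)^{-\frac12}\big)^{d_{\hom}}
=\frac1{\Gamma(\frac{d_{\hom}}2+1)}\int_G|f(g)|^{d_{\hom}}\,\tau(e^{-P^{\rm top}_g})\,dg.
\end{equation}
Here $\mu(k,\cdot)$, $k\geqslant0$, are the singular values, $M_f$ is multiplication by $f$, $\tau$ is the Plancherel trace, and $P^{\rm top}_g$ is the top degree part of $P$ frozen at $g$. For sub-Laplacians on closed manifolds, the corresponding formula is due to M\'etivier \cite{Met} in the equiregular case; see \cite{CHT} for singular structures. Fefferman and Phong \cite{FP} proved that the eigenvalue counting function satisfies
\begin{equation}\label{fp formula}
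N_P(\lambda)\asymp\int\frac{dx}{V(x,\lambda^{-1/2})},
\end{equation}
where $V(x,r)$ is the volume of the Carnot--Carath\'eodory ball. For a fixed sub-Laplacian on a group of polynomial growth, analogous estimates hold at all scales \cite{VSC}. The constants in these estimates depend on the operator.

For homogeneous Riemannian manifolds, some one-sided estimates are known to be uniform. Li \cite{Li} proved that $\lambda_1\diam^2\geqslant\pi^2/4$ in the compact case, and Judge and Lyons \cite{JL} bounded the spectral function from above in terms of volumes of balls. The opposite inequalities call for a doubling estimate $V(2r)\leqslant DV(r)$ which does not depend on the metric. On nilpotent groups, such estimates come from the description of balls by commutators; see \cite{Gui} and, for discrete groups, \cite{BT,Tao}.

Eldredge, Gordina and Saloff-Coste \cite{EGS1} conjectured that on each compact connected Lie group, one doubling constant serves for all left-invariant Riemannian metrics. They proved this for $SU(2)$, and later for quotients of $SU(2)\times\R^k$ \cite{EGS2}. Apart from tori, these are the cases known to us. The weaker conjecture that $\lambda_1\diam^2$ is bounded above is studied in \cite{ELau}. The Bishop--Gromov theorem does not settle these questions, because the Ricci curvature of such metrics is not bounded below at fixed diameter.

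Entropy has been used in place of curvature by Besson, Courtois, Gallot and Sambusetti \cite{BCGS}, for Gromov hyperbolic spaces and at large radii. We make no hyperbolicity assumption, and our estimate holds at all radii.

\subsection{Homogeneous geometries}

\begin{definition}
A homogeneous geometry is a triple $X=(G,H,E)$ such that
\begin{enumerate}[{\rm (i)}]
\item $G$ is a connected Lie group, $H$ is a compact subgroup, $G/H$ is simply connected, and $G$ acts effectively on $G/H$;
\item $E\subset\gf/\hf$ is compact, convex, symmetric and $\Ad(H)$-invariant, and its preimage in $\gf$ generates the Lie algebra $\gf$.
\end{enumerate}
It is sub-Riemannian if $E$ is an ellipsoid in its linear span, and Riemannian if this span is also the whole of $\gf/\hf$.
\end{definition}

We also write $X$ for the manifold $G/H$, and $o$ for its base point. Translating $E$ gives a subset $E_x\subset T_xX$ for each $x$. The distance $d(x,y)$ is the infimum of the times needed to join $x$ to $y$ by a Lipschitz curve with $\dot\gamma\in E_\gamma$ almost everywhere. By Chow's theorem, $d$ is a length metric inducing the manifold topology. Being homogeneous and locally compact, it is proper and geodesic. All balls $B(x,r)$ are closed. We fix a $G$-invariant measure $m$, put $V_X(r)=m(B(o,r))$, and define the \emph{volume entropy}
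\[
h(X)=\limsup_{r\to\infty}\frac{\log V_X(r)}{r}.
\]
A simply connected homogeneous Riemannian manifold is a homogeneous geometry, with $G$ the identity component of its isometry group.

\begin{definition}
A locally homogeneous geometry is a quotient $\Mc=\Gamma\backslash X$, where $\Gamma$ is a group of diffeomorphisms which acts freely and properly discontinuously and preserves $m$ and the field $E_x$. We write $V(x,r)$ for the measure of the ball $B(x,r)\subset\Mc$, and we set $h(\Mc)=h(X)$.
\end{definition}

This class contains all left-invariant Riemannian, sub-Riemannian and sub-Finsler structures on connected Lie groups, and all invariant ones on quotients by compact subgroups. By Singer's theorem \cite{Sin}, it contains all complete connected locally homogeneous Riemannian manifolds.

There are two important cases with $h=0$. The first is a homogeneous space of a compact connected Lie group, since its fundamental group is virtually abelian. The second is a connected Lie group of polynomial growth, since that property depends only on the Lie algebra \cite{Gui,Jen}. When $h=0$, we read $1/h$ as $\infty$.

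\subsection{Differential operators}
Let $\Mc$ be sub-Riemannian, with horizontal gradient $\nabla$.

\begin{definition}\label{operator definition}
Let $\Lambda\geqslant1$. An operator of class $\Lambda$ is the self-adjoint operator $P\geqslant0$ on $L_2(\Mc,m)$ associated with the closure of the form
\[
u\mapsto\int_{\Mc}\langle a\nabla u,\nabla u\rangle\,dm,\quad u\in C_c^\infty(\Mc),
\]
where $a$ is a measurable field of symmetric endomorphisms of the horizontal bundle with $\Lambda^{-1}\leqslant a\leqslant\Lambda$.
\end{definition}

Every Laplacian or sub-Laplacian of a locally homogeneous metric is of class $1$, however degenerate the metric is. In particular, this applies to $P=-\sum_jY_j^2$ for any finite family of left-invariant vector fields generating the Lie algebra of a unimodular group.

The heat kernel $p_t(x,y)$ of $P$ is continuous. The \emph{spectral function} $e(\lambda,x)$ is the value at $(x,x)$ of the kernel of $\chi_{[0,\lambda]}(P)$, so that $p_t(x,x)=\int_{[0,\infty)}e^{-t\lambda}\,de(\lambda,x)$. If $\Mc$ is compact, then $N_P(\lambda)=\int e(\lambda,x)\,dm(x)$. If $P$ is invariant on a unimodular group, then $e(\lambda,x)=\tau(\chi_{[0,\lambda]}(P))$.

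\subsection{Main Results}
From now on, $n\geqslant1$ is fixed, all geometries have dimension at most $n$, and
\[
\nu=1+\frac{n(n-1)}2.
\]
The letter $K$ stands for a constant $K\geqslant1$ depending only on $n$, and $C$ for one depending only on $n$ and $\Lambda$. Both may change from one occurrence to the next.

\begin{theorem}\label{weyl theorem}
Let $\Mc$ be a locally homogeneous sub-Riemannian geometry of entropy $h$, and let $P$ be of class $\Lambda$. For all $x\in\Mc$ and all $\lambda>0$ with $\lambda\geqslant Ch^2$,
\[
\frac{C^{-1}}{V(x,\lambda^{-1/2})}\leqslant e(\lambda,x)\leqslant\frac{C}{V(x,\lambda^{-1/2})}.
\]
If $h=0$, then also, for all $t>0$ and $x,y\in\Mc$,
\begin{equation}\label{gaussian}
\frac{C^{-1}}{V(x,\sqrt t)}e^{-Cd(x,y)^2/t}\leqslant p_t(x,y)\leqslant\frac{C}{V(x,\sqrt t)}e^{-d(x,y)^2/(Ct)}.
\end{equation}
\end{theorem}

For compact $\Mc$, integration gives \eqref{fp formula} with constants independent of the metric. As explained in \cite{EGS1}, spectral estimates of this kind follow by standard methods from uniform doubling. The essential new statement is therefore the following.

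\begin{theorem}\label{volume theorem}
Let $\Mc$ be a locally homogeneous geometry of entropy $h$. For all $x\in\Mc$ and $0<r\leqslant R$,
\[
\frac{V(x,R)}{V(x,r)}\leqslant K\Big(\frac Rr\Big)^{\nu}e^{KhR}.
\]
\end{theorem}

Taking $h=0$ and $R=2r$, we obtain the conjecture of \cite{EGS1} in a stronger form.

\begin{corollary}
There is a constant $D_n$ such that $V(2r)\leqslant D_nV(r)$ for all $r>0$, for every left-invariant Riemannian or sub-Riemannian metric on every connected Lie group of polynomial growth and dimension at most $n$. The same holds for all invariant metrics on homogeneous spaces of compact connected Lie groups, provided the space has dimension at most $n$.
\end{corollary}

No further groups can be included, since doubling implies polynomial growth. By Gromov's criterion, Theorem \ref{volume theorem} also shows that the compact locally homogeneous manifolds of bounded dimension, diameter and entropy form a Gromov--Hausdorff precompact family.

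The proof also shows that, at each scale up to $1/h$, a homogeneous geometry is equivalent to one of bounded curvature.

\begin{definition}
Let $\kappa\geqslant1$ and $r>0$. A $(\kappa,r)$-model of a homogeneous geometry $X$ is a Riemannian homogeneous geometry $X'$ with $\dim X'\leqslant\dim X$, possibly a point, together with a surjection $\pi:X\to X'$ such that
\[
\kappa^{-1}d'(\pi x,\pi y)\leqslant d(x,y)\leqslant\kappa\, d'(\pi x,\pi y)+\kappa r,\quad x,y\in X.
\]
\end{definition}

\begin{theorem}\label{model theorem}
Let $X$ be a homogeneous geometry, and let $r>0$ satisfy $rh(X)\leqslant1$. Then $X$ has a $(K,r)$-model whose sectional curvatures lie in $[-Kr^{-2},Kr^{-2}]$.
\end{theorem}

We record two spectral consequences. The second is a counterpart of \eqref{lmsz formula} at a finite index.

\begin{corollary}\label{eigenvalue corollary}
Let $\Mc$ be a homogeneous space of a compact connected Lie group, of positive dimension, with an invariant Riemannian or sub-Riemannian metric. The eigenvalues $0=\lambda_0<\lambda_1\leqslant\cdots$ of its Laplacian satisfy
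\[
K^{-1}k^{2/\nu}\leqslant\lambda_k\diam(\Mc)^2\leqslant Kk^2,\quad k\geqslant1.
\]
\end{corollary}

\begin{corollary}\label{singular value corollary}
Let $P$ be of class $\Lambda$ on a connected Lie group of polynomial growth with a left-invariant sub-Riemannian metric. Let $f$ be the indicator function of a ball of radius $R$, and let $0<r\leqslant\min\{R,1\}$. For integers $k\geqslant0$,
\begin{align*}
\mu\big(k,M_f(1+P)^{-\frac12}\big)&\leqslant Cr&&\text{if }\ k\geqslant CV(R)/V(r),\\
\mu\big(k,M_f(1+P)^{-\frac12}\big)&\geqslant C^{-1}r&&\text{if }\ k<C^{-1}V(R)/V(r).
\end{align*}
\end{corollary}

Unlike \eqref{lmsz formula}, our results are estimates rather than limits, and they concern operators of second order. The constants are obtained by compactness and are not effective.

Let us describe the proof. We attach to $X$ a \emph{frequency} $\sigma$, built from traces in the adjoint representation. Below the scale $1/\sigma$, a trace identity shows that long commutators are bounded combinations of short ones. Balls then behave as they do in a nilpotent group. At the scale $1/\sigma$, one of three things happens: the entropy becomes visible, or the space fibres with compact fibres of diameter $O(1/\sigma)$, or an equivalent metric has a larger isometry group. The last two events can occur only a bounded number of times.

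Several ingredients have a history. The description of balls by commutators goes back to Nagel, Stein and Wainger \cite{NSW}, and its uniformity under a finite generation condition to Street \cite{Str}. The trace identity comes from the invariant theory of matrices \cite{Pro}, and is close in spirit to Bochi's inequalities \cite{Boc}. Taking limits of homogeneous spaces through their brackets is the approach of J.~Lauret \cite{JLau}. Turning rotations into isometries is the idea behind the nilshadow and the modifications of \cite{Ale,GW}.

\subsection{Examples}

\begin{example}
Let $\gf$ have a basis $Y_0,\ldots,Y_{n-1}$, $n\geqslant2$, whose only non-zero brackets are $[Y_0,Y_j]=Y_{j+1}$ for $1\leqslant j\leqslant n-2$. Let $E$ be the unit disc in the span of $Y_0$ and $Y_1$. This filiform group is graded, with $d_{\hom}=1+1+2+\cdots+(n-1)=\nu$, so $V(r)=V(1)r^\nu$. Hence the exponent in Theorem \ref{volume theorem} is optimal. Riemannian metrics on the same group show this as well, for large $r$.
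\end{example}

\begin{example}
Hyperbolic $n$-space has $h=n-1$, and $e(\lambda,x)=0$ for $\lambda<h^2/4$. Hence the restriction $\lambda\geqslant Ch^2$ in Theorem \ref{weyl theorem} cannot be removed.
\end{example}

\begin{example}
Let $[Y_0,Y_1]=Y_2$, $[Y_0,Y_2]=-Y_1$ and $[Y_1,Y_2]=0$, and let $E$ be the unit disc in the span of $Y_0$ and $Y_1$. At small scales, the simply connected group looks like the Heisenberg group. Beyond scale $1$, the rotation generated by $Y_0$ makes $Y_1$ and $Y_2$ interchangeable, and Euclidean $\R^3$ is a model. This model has a larger stabiliser than the original geometry.
\end{example}

\subsection{Structure of the paper}
\begin{itemize}
\item In Section \ref{sec-analysis}, we collect facts on covering numbers and relate entropy to the adjoint representation.
\item In Section \ref{sec-trace}, we define the frequency and construct an inner product in which the bracket is bounded.
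\item In Section \ref{sec-special}, we prove the volume estimate with the frequency in place of the entropy.
\item In Section \ref{sec-general}, we prove Theorems \ref{volume theorem} and \ref{model theorem}.
\item In Section \ref{sec-spectral}, we prove the spectral estimates.
\item In Appendix \ref{sec-stability}, we prove an equivariant stability lemma for semisimple subalgebras.
\end{itemize}

\section{Analysis on homogeneous geometries}\label{sec-analysis}

In this section, we fix notation for a homogeneous geometry $X=(G,H,E)$ and prove two lemmas on its entropy.

\subsection{The Killing complement}
The group $H$ is connected, because $G/H$ is simply connected. It acts faithfully on $T_oX$, because it acts effectively by isometries of some Riemannian metric. Thus
\[
\dim H\leqslant\tfrac12n(n-1),\qquad N:=\dim G\leqslant\tfrac12n(n+1).
\]
Let $\Kil(U,W)=\tr(\ad U\ad W)$ be the Killing form of $\gf$. For $0\neq Z\in\hf$, the operator $\ad Z$ is skew for some inner product, and it is non-zero since the action is effective. So $\Kil$ is negative definite on $\hf$, and its orthogonal complement $\mf$ satisfies $\gf=\hf\oplus\mf$ and $\Ad(H)\mf=\mf$.

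\emph{We always regard $E$ as a subset of $\mf$.} A curve with $\dot\gamma\in E_\gamma$ lifts to a curve in $G$ with $g^{-1}\dot g\in E$. For $g\in G$, put $|g|=d(o,go)$. This function is proper, symmetric and subadditive. It vanishes on $H$, and $|\exp tY|\leqslant|t|$ for $Y\in E$.

Replacing $E$ by $rE$ divides distances by $r$ and multiplies the entropy by $r$. We refer to this as rescaling.

\subsection{Covering numbers}
Let $\Cov(R,r)=\Cov_X(R,r)$ be the least number of balls of radius $r$ which cover a ball of radius $R$. Then
\begin{gather}
\frac{V_X(R)}{V_X(r)}\leqslant\Cov(R,r)\leqslant\frac{V_X(R+r/2)}{V_X(r/2)},\label{cov volume}\\
\Cov(R,r)\leqslant\Cov(R,s)\Cov(s,r),\qquad\Cov(R,s)\leqslant\Cov(2s,s)^{\lceil R/s\rceil}.\label{cov product}
\end{gather}
The upper bound in \eqref{cov volume} comes from a maximal set of points at mutual distances greater than $r$. The last inequality follows by iterating $\Cov(R+s,s)\leqslant\Cov(R,s)\Cov(2s,s)$, which holds since $d$ is geodesic. In particular, $h(X)$ is finite and equals $\limsup_{R\to\infty}R^{-1}\log\Cov(R,r)$ for every fixed $r$.

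\begin{lemma}\label{model lemma}
Let $X'$ be a $(\kappa,r)$-model of $X$. Then
\begin{enumerate}[{\rm (i)}]
\item $h(X')\leqslant\kappa h(X)$;
\item $\Cov_X(R,3\kappa s)\leqslant\Cov_{X'}(\kappa R,s)$ for $R>0$ and $s\geqslant r$;
\item a $(\kappa',r)$-model of $X'$ is a $(2\kappa\kappa',r)$-model of $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $\pi$ is $\kappa$-Lipschitz, and $B(\pi o,R)\subset\pi B(o,\kappa R+\kappa r)$. Hence $\Cov_{X'}(R,\kappa)\leqslant\Cov_X(\kappa R+\kappa r,1)$, which gives (i). For (ii), note that $\pi B(o,R)\subset B(\pi o,\kappa R)$ and that the preimage of a ball of radius $s$ has diameter at most $3\kappa s$. For (iii), compose the two maps.
\end{proof}

\subsection{Entropy and the adjoint representation}

\begin{lemma}\label{entropy lemma}
If $g\in G$ and $z$ is an eigenvalue of $\Ad g$, then $\big|\log|z|\big|\leqslant2h(X)|g|$.
\end{lemma}
\begin{proof}
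Replacing $g$ by $g^{-1}$ if necessary, we may assume $|z|>1$. Let $\uf\subset\gf$ be the real form of the sum of the generalised eigenspaces of $\Ad g$ for eigenvalues of modulus greater than $1$. It is a subalgebra, and $\ad U$ is nilpotent for $U\in\uf$. The map $\ad$ is injective on $\uf$, since $\Ad g$ fixes the centre of $\gf$. Therefore $U\mapsto\Ad(\exp U)=e^{\ad U}$ is injective and proper on $\uf$. It follows that $\exp\uf$ is a closed nilpotent subgroup of $G$. Conjugation by $g$ multiplies its Haar measure by at least $|z|$.

Let $F=\{u\in\exp\uf:|u|\leqslant2\}$, a compact neighbourhood of the identity in $\exp\uf$. Choose a maximal subset $u_1,\ldots,u_p$ of $g^kFg^{-k}$ with $|u_i^{-1}u_j|>2$ for $i\neq j$. The sets $u_jF$ cover $g^kFg^{-k}$, so $p\geqslant|z|^k$. The balls $B(u_jo,1)$ are disjoint and lie in $B(o,2k|g|+3)$. Thus
\[|z|^kV_X(1)\leqslant V_X(2k|g|+3),\quad k\geqslant1,
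\]
and the assertion follows on letting $k\to\infty$.
\end{proof}

\section{Trace identities}\label{sec-trace}

In this section, we show that a bound on finitely many traces produces an inner product on $\gf$ with bounded structure constants. We assume that $X$ is not a point, and we put $\ell=2^N$.

\subsection{Products of matrices}
The following is a consequence of a classical identity; compare \cite{Pro}.

\begin{lemma}\label{trace lemma}
Let $A_1,\ldots,A_\ell$ be real $N\times N$ matrices. Suppose that every non-empty product of at most $\ell$ of them has trace of modulus at most $1$. Then $A_1\cdots A_\ell$ is a linear combination of products of fewer than $\ell$ of these matrices, the empty product included, with coefficients whose moduli sum to at most $K$.
\end{lemma}
\begin{proof}
The Nagata--Higman theorem \cite{Hig} states that, in characteristic zero, an associative algebra satisfying $y^N=0$ identically has all products of $2^N-1$ elements equal to zero. Hence, in the free algebra over $\mathbb Q$, there is an identity
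\[
x_1\cdots x_\ell=\sum_jc_j\,a_j\,y_j^N\,b_j,
\]
where the $a_j,b_j$ are possibly empty monomials and the $y_j$ are polynomials without constant term. Substitute $x_i=t_iA_i$ with scalar variables $t_i$. By the Cayley--Hamilton theorem and Newton's formulas, $y^N=\sum_{k=1}^Nq_k(y)y^{N-k}$, where $q_k(y)$ is a polynomial without constant term in $\tr y,\ldots,\tr y^k$.

Now take the coefficient of $t_1\cdots t_\ell$. This expresses $A_1\cdots A_\ell$ as a universal linear combination of terms $\tr(w_1)\cdots\tr(w_k)\,w_0$ with $k\geqslant1$. Here the products $w_1,\ldots,w_k$ are non-empty, and $w_0,\ldots,w_k$ have total length $\ell$. In particular, $w_0$ has length less than $\ell$.
\end{proof}

\subsection{The adapted inner product}

\begin{definition}
The frequency of $X$ is
\[
\sigma(X)=\max\big\{|\tr(\ad Y_1\cdots\ad Y_k)|^{1/k}\,:\,1\leqslant k\leqslant\ell,\ Y_1,\ldots,Y_k\in E\big\}.
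\]
A point has frequency $0$.
\end{definition}

Replacing $E$ by $rE$ multiplies $\sigma$ by $r$. Let $\hf_1=\{Z\in\hf:-\Kil(Z,Z)\leqslant1\}$. A \emph{word} is an expression
\[
\ad Y_1\cdots\ad Y_k\,W,\qquad0\leqslant k<\ell,\quad Y_j\in E,\quad W\in E\cup\hf_1.
\]
Its \emph{degree} is $k+1$ if $W$ is taken from $E$, and $k$ if $W$ is taken from $\hf_1$. Let $Q\subset\gf$ be the convex hull of all words. It is compact, symmetric and $\Ad(H)$-invariant.

\begin{lemma}\label{inner product lemma}
Suppose $\sigma(X)\leqslant1$. There is an $\Ad(H)$-invariant inner product on $\gf$, with unit ball $\Bb$, such that $\Bb\subset Q\subset\sqrt N\,\Bb$ and
\begin{gather}
\|[U,W]\|\leqslant K\|U\|\,\|W\|,\quad U,W\in\gf,\label{bounded bracket}\\
K^{-1}\|Z\|^2\leqslant-\Kil(Z,Z)\leqslant K\|Z\|^2,\quad Z\in\hf.\label{killing bound}
\end{gather}
\end{lemma}
\begin{proof}
By Lemma \ref{trace lemma}, $(\ad Y)Q\subset KQ$ for $Y\in E$. Thus the span of $Q$ contains $E$ and $\hf$, and it is stable under $\ad E$ and $\ad\hf$. So it equals $\gf$. Let $\Bb$ be the ellipsoid of maximal volume in $Q$. By John's theorem, it is unique, hence $\Ad(H)$-invariant, and $Q\subset\sqrt N\,\Bb$.

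We now have $\|\ad Y\|\leqslant K$ for $Y\in E$. For $Z\in\hf_1$, the operator $\ad Z$ is skew, so $\|\ad Z\|^2\leqslant-\Kil(Z,Z)\leqslant1$. If $U$ is a word, then $\ad U$ is an iterated commutator of at most $\ell$ such operators, so $\|\ad U\|\leqslant K$. By convexity, this holds for all $U\in\Bb$. This proves \eqref{bounded bracket} and the upper bound in \eqref{killing bound}. The lower bound follows from $\hf_1\subset\sqrt N\,\Bb$.
\end{proof}

We call this the \emph{adapted} inner product. Determinants and volumes in $\gf$ are taken with respect to it. The next lemma is the source of the exponent $\nu$.

\begin{lemma}\label{basis lemma}
Suppose $\sigma(X)\leqslant1$. There are words $U_1,\ldots,U_N$, with degrees summing to at most $\nu$, such that $|\det(U_1,\ldots,U_N)|\geqslant K^{-1}$.
\end{lemma}
\begin{proof}
Otherwise, there is a sequence of geometries along which the largest such determinant tends to $0$. We may assume that $N$ and $q=\dim X$ are constant. Identify each Lie algebra, with its adapted inner product, with Euclidean $\R^N$. By Lemma \ref{inner product lemma}, we may assume that the brackets converge and that the sets $E$ and $\hf_1$ converge in the Hausdorff metric. We keep the same letters for the limits.

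By \eqref{killing bound}, the limit $\hf_1$ spans a subalgebra $\hf$ of codimension $q$. The limit $E$ is invariant under $e^{\ad\hf}$, so $[\hf,E]\subset\spn E$. The limit words span $\gf$, since their convex hull contains the unit ball. Put
\[
F_1=\hf+\spn E,\qquad F_{k+1}=F_k+[E,F_k].
\]
The space $F_k$ is spanned by $\hf_1$ and by brackets of at most $k$ elements of $E$. If $F_{k+1}=F_k$, then $F_k$ contains all words and equals $\gf$. If $\dim F_1/\hf\leqslant1$, then $F_1$ is a subalgebra, so $F_1=\gf$. In all cases, therefore, $\dim F_k/\hf\geqslant\min\{k+1,q\}$.

It follows that a basis of $\hf$, consisting of words of degree $0$, can be completed to a basis of $\gf$ by $q$ words of degrees at most $1,1,2,\ldots,q-1$. These degrees sum to at most $\nu$. The determinant of this basis is non-zero, and it is a limit of determinants of words of the same degrees along the sequence. This is a contradiction.
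\end{proof}

\section{Estimates in terms of the frequency}\label{sec-special}

In this section, we prove the special cases of Theorems \ref{volume theorem} and \ref{model theorem} in which the entropy is replaced by the frequency. Both are trivial for a point.

Suppose $\sigma(X)\leqslant1$. We use two standard consequences of \eqref{bounded bracket}. First, the Baker--Campbell--Hausdorff series $U*W$ converges on $K^{-1}\Bb\times K^{-1}\Bb$, with first and second derivatives bounded by $K$, and $\exp U\exp W=\exp(U*W)$. Second, let $g(t)$ be a curve starting at the identity. Solving $\dot U=\frac{\ad U}{1-e^{-\ad U}}(g^{-1}\dot g)$ shows that
\begin{equation}\label{short curves}
\int_0^T\|g^{-1}\dot g\|\,dt\leqslant\delta\leqslant K^{-1}\quad\Longrightarrow\quad g(T)\in\exp(2\delta\Bb).
\end{equation}
Neither fact requires the exponential map to be injective.

\begin{lemma}\label{ball box lemma}
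Suppose $\sigma(X)\leqslant1$. There is $\varepsilon>0$, depending only on $n$, such that $|\exp U|\leqslant K$ for all $U\in\varepsilon Q$.
\end{lemma}
\begin{proof}
For a word $U=\ad Y_1\cdots\ad Y_k\,W$ and $0<t\leqslant1$, \eqref{bounded bracket} gives
\[
\big\|U-t^{-k}(e^{t\ad Y_1}-1)\cdots(e^{t\ad Y_k}-1)W\big\|\leqslant Kt.
\]
Replace each word in Lemma \ref{basis lemma} by this approximation. Fix $t$, depending only on $n$, so small that at least half of the determinant is retained. Expanding the determinant by multilinearity, we find vectors $U_j'=\Ad(g_j)W_j$ with
\[
|\det(U_1',\ldots,U_N')|\geqslant K^{-1},\qquad\|U_j'\|\leqslant K.
\]
Here $W_j\in E\cup\hf_1$, and $g_j$ is a product of fewer than $\ell$ factors $\exp(tY)$ with $Y\in E$. In particular, $|g_j|\leqslant\ell$.

On a cube $\max_j|s_j|\leqslant K^{-1}$, consider $\Phi(s)=(s_1U_1')*\cdots*(s_NU_N')$. We have $\Phi(0)=0$ and $\|D\Phi(0)^{-1}\|\leqslant K$, and the second derivatives of $\Phi$ are bounded by $K$. By the inverse function theorem, the image of $\Phi$ contains $K^{-1}\Bb$, and hence $\varepsilon Q$ for a suitable $\varepsilon$. Finally,
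\[
|\exp\Phi(s)|=\Big|\prod_{j=1}^Ng_j\exp(s_jW_j)g_j^{-1}\Big|\leqslant N(2\ell+1).\qedhere
\]
\end{proof}

The adapted inner product defines a left-invariant and right-$H$-invariant Riemannian metric on $G$. Let $X^\flat$ be $G/H$ with the quotient Riemannian metric.

\begin{proposition}\label{flat proposition}
Suppose $\sigma(X)\leqslant1$. Then $X^\flat$, with the identity map, is a $(K,1)$-model of $X$. Its sectional curvatures lie in $[-K,K]$.
\end{proposition}
\begin{proof}
Since $E\subset\sqrt N\,\Bb$, we have $d^\flat\leqslant\sqrt N\,d$. By \eqref{short curves} and Lemma \ref{ball box lemma}, $d^\flat(x,y)\leqslant K^{-1}$ implies $d(x,y)\leqslant K$. Subdividing a geodesic of $X^\flat$, we obtain $d\leqslant Kd^\flat+K$.

The curvature of $G$ is a quadratic expression in the structure constants of an orthonormal basis. O'Neill's formula adds the term $\frac34\|[U,W]^{\rm vert}\|^2$ for orthonormal $U,W$ orthogonal to $\hf$ in the adapted inner product. Both are bounded by \eqref{bounded bracket}.
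\end{proof}

\begin{proposition}\label{frequency proposition}
For every homogeneous geometry $X$ and all $0<r\leqslant R$,
\[
\Cov_X(R,r)\leqslant K\Big(\frac Rr\Big)^\nu e^{K\sigma(X)R}.
\]
\end{proposition}
\begin{proof}
{\bf Step 1:} Suppose $\sigma(X)\leqslant1$ and $0<r\leqslant1$. Let $Q_r\subset Q$ be the convex hull of the words of $(G,H,rE)$. With $U_j$ as in Lemma \ref{basis lemma}, it contains the vectors $\pm r^{\deg U_j}U_j$. So its volume is at least $K^{-1}r^\nu$. Lemma \ref{ball box lemma}, applied to $(G,H,rE)$, gives
\begin{equation}\label{small box}
|\exp W|\leqslant Kr,\quad W\in\varepsilon Q_r.
\end{equation}
Decrease $\varepsilon$, in a way depending only on $n$, so that for each $U\in\varepsilon Q$ the map $W\mapsto U*W$ is injective on $\varepsilon Q$ and has Jacobian at least $\frac12$.

Choose a maximal family $T_1,\ldots,T_p\in\varepsilon Q$ for which the sets $T_j*(\varepsilon Q_r)$ are disjoint. These sets lie in $K\Bb$, so $p\leqslant Kr^{-\nu}$. By maximality, for every $U\in\varepsilon Q$ there are $j$ and $W,W'\in\varepsilon Q_r$ with $U*W=T_j*W'$. Then $\exp U=\exp T_j\exp W'\exp(-W)$. By \eqref{small box}, the point $(\exp U)o$ is within $Kr$ of $(\exp T_j)o$.

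By \eqref{short curves}, there is $\delta\in(0,1]$, depending only on $n$, such that $B(o,\delta)\subset\exp(\varepsilon Q)o$. Thus $\Cov(\delta,Kr)\leqslant Kr^{-\nu}$. Replacing $r$ by $r/K$, we obtain
\[
\Cov(\delta,r)\leqslant Kr^{-\nu},\quad0<r\leqslant1.
\]

{\bf Step 2:} Now let $\sigma=\sigma(X)$ be arbitrary. If $r\leqslant R$ and $\sigma R\leqslant\delta$, then Step 1 applied to $(G,H,\frac R\delta E)$ gives $\Cov(R,r)\leqslant K(R/r)^\nu$. If $\sigma R>\delta$, put $s=\delta/(2\sigma)$. By \eqref{cov product} and the case just proved,
\[
\Cov(R,r)\leqslant\Cov(2s,s)^{\lceil R/s\rceil}\Cov(s,r)\leqslant K^{\lceil R/s\rceil}\cdot K(R/r)^\nu.
\]
Here we use that $\Cov(s,r)=1$ when $r\geqslant s$. This completes the proof.
\end{proof}

\section{Proof of the volume comparison theorem}\label{sec-general}

The frequency can be arbitrarily large while the entropy is zero. In this section, we show that the geometry then has a simpler model at the scale $1/\sigma$. Define the \emph{complexity} of $X=(G,H,E)$ by
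\[
c(X)=n^2\dim X-\dim H\in\{0,1,\ldots,n^3\}.
\]
It decreases if $\dim X$ decreases, and also if $\dim X$ is unchanged and $\dim H$ increases.

\subsection{The reduction theorem}

\begin{theorem}\label{reduction theorem}
There is $K_0\geqslant1$, depending only on $n$, such that every homogeneous geometry $X$ with $\sigma=\sigma(X)>0$ satisfies one of the following:
\begin{enumerate}[{\rm (i)}]
\item $\sigma\leqslant K_0h(X)$;
\item $X$ has a $(K_0,1/\sigma)$-model $X'$ with $c(X')<c(X)$.
\end{enumerate}
\end{theorem}

Theorem \ref{reduction theorem} is the main step of the paper. Its proof uses the following classical results.
\begin{enumerate}[(a)]
\item Let $J$ be a compact subgroup of a Lie group, and let $\mathcal U$ be a neighbourhood of the identity. Every compact subgroup lying in a small enough neighbourhood of $J$ is conjugate to a subgroup of $J$ by an element of $\mathcal U$ \cite{MZ}.
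\item A compact group of automorphisms of a real Lie algebra preserves some Levi subalgebra \cite{Mos}.
\item In a real Lie algebra, the radical is the Killing-orthogonal complement of the derived algebra. Every derivation maps the radical into the nilradical, and the nilradical lies in the kernel of the Killing form \cite[Chapter III]{Jac}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{reduction theorem}]
By rescaling, it suffices to treat $\sigma=1$. Suppose that both alternatives fail for $X_i=(G_i,H_i,E_i)$ with $K_0=i$, where $\sigma(X_i)=1$. In particular, $h(X_i)\to0$. We pass to subsequences freely, and we assume that $N=\dim G_i$ and $\dim H_i$ are constant. In this proof, ``bounded'' means bounded independently of $i$.

{\bf Step 1: the limit algebra.} Identify $\gf_i$, with its adapted inner product, with Euclidean $\R^N$. By \eqref{bounded bracket}, we may assume that the brackets converge. Call the limit Lie algebra $\gf$. We write $\ad_i,\Kil_i$ for the objects attached to $\gf_i$, and $\ad,\Kil$ for those attached to $\gf$.

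We may also assume that $\hf_i$ converges to a subalgebra $\hf$, and that the groups $\Ad(H_i)\subset O(N)$ converge in the Hausdorff metric. Their limit $J$ is a compact connected group of automorphisms of $\gf$ preserving $\hf$. By (a), after changing the identifications by orthogonal maps tending to the identity, we have
\begin{equation}\label{inside J}
\Ad(H_i)\subset J.
\end{equation}
By \eqref{killing bound}, $\Kil$ is negative definite on $\hf$. Its orthogonal complement $\mf$ is $J$-invariant and contains all limits of points of $E_i$. Since $\sigma(X_i)=1$ and the sets $E_i$ are bounded, there are $k\geqslant1$ and $Y_1,\ldots,Y_k\in\mf$ with
\begin{equation}\label{nonzero trace}
\tr(\ad Y_1\cdots\ad Y_k)\neq0.
\end{equation}

For fixed $U\in\R^N$, Proposition \ref{flat proposition} gives $|\exp U|\leqslant K\|U\|+K$ in each $G_i$. By Lemma \ref{entropy lemma}, the real parts of the eigenvalues of $\ad_iU$ tend to $0$. Hence all eigenvalues of $\ad U$ are purely imaginary. Consequently $\Kil(U,U)\leqslant0$, with equality only if $\ad U$ is nilpotent.

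The kernel of $\Kil$ is therefore an ideal of $\ad$-nilpotent elements. By Engel's theorem, it acts on $\gf$ by strictly triangular matrices in some basis. By \eqref{nonzero trace}, it does not contain $\mf$. As $\Kil$ is semidefinite, we conclude that
\begin{equation}\label{negative direction}
\Kil(Y,Y)<0\quad\text{for some }Y\in\mf.
\end{equation}

Using (b), choose a $J$-invariant Levi subalgebra $\sfr\subset\gf$. All its $\ad$-eigenvalues are imaginary, so its own Killing form is negative definite. We distinguish two cases.

{\bf Step 2: if $\sfr\not\subset\hf$, the dimension drops.} By Lemma \ref{stability lemma} and \eqref{inside J}, for large $i$ there are Lie algebra homomorphisms $\phi_i:\sfr\to\gf_i$ which tend to the inclusion and commute with $\Ad(H_i)$. The simply connected group $S$ with Lie algebra $\sfr$ is compact, by Weyl's theorem. Let $S_i\subset G_i$ be its image under the homomorphism integrating $\phi_i$. Then $S_i$ is compact, connected and normalised by $H_i$. So $L_i=S_iH_i$ is a compact connected group. For large $i$ we have $\phi_i(\sfr)\not\subset\hf_i$, and hence $\dim L_i>\dim H_i$.

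Every element of $S$ is the exponential of a vector in a fixed bounded subset of $\sfr$. Hence every element of $S_i$ has the form $\exp U$ with $\|U\|$ bounded. By \eqref{bounded bracket}, the groups $\Ad(L_i)$ are bounded. Moreover, the orbits $L_io=S_io$ have bounded diameter in $X_i^\flat$.

Average the adapted inner product over $\Ad(L_i)$. The result is equivalent to the adapted one, with bounded constants. It induces Riemannian metrics on $G_i/H_i$ and on $X_i'=G_i/L_i$. The projection between these spaces is a Riemannian submersion whose fibres are connected and have bounded diameter. In particular, $X_i'$ is simply connected.

Together with Proposition \ref{flat proposition}, this shows that $X_i'$ is a $(\kappa,1)$-model of $X_i$ with $\kappa$ bounded. Since $\dim X_i'<\dim X_i$, this is a contradiction for large $i$.

{\bf Step 3: if $\sfr\subset\hf$, a new derivation appears.} Let $\rf$ and $\nf$ be the radical and nilradical of $\gf$. By (c), $\rf$ is $\Kil$-orthogonal to $\sfr$. Since $\Kil$ is definite on $\sfr$ and $\gf=\sfr\oplus\rf$, the orthogonal complement of $\sfr$ is exactly $\rf$. Hence $\mf\subset\rf$.

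As $J$ is connected, (c) shows that it acts trivially on $\rf/\nf$. Average the vector $Y$ from \eqref{negative direction} over $J$. This changes it by an element of $\nf$. We obtain a $J$-fixed vector $Y_0\in\mf$ with $\Kil(Y_0,Y_0)<0$.

Put $A_i=\ad_iY_0$ and $A=\ad Y_0$, so that $A_i\to A$. By \eqref{inside J}, $A_i$ commutes with $\Ad(H_i)$ and vanishes on $\hf_i$. The spectrum of $A$ is $\sqrt{-1}\,\Omega$, for a finite symmetric set $\Omega\subset\R$ containing $0$. Choose $\eta>0$ such that
\[
\omega,\omega',\omega''\in\Omega,\quad|\omega+\omega'-\omega''|\leqslant3\eta\quad\Longrightarrow\quad\omega+\omega'=\omega''.
\]
For large $i$, each eigenvalue of $A_i$ is at distance less than $\eta$ from exactly one point $\sqrt{-1}\,\omega$. Let $\Pi_{i,\omega}$ be the Riesz projection of $A_i$ for this cluster of eigenvalues. These projections converge to those of $A$. Define the real operator
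\[
D_i=\sum_{\omega\in\Omega}\sqrt{-1}\,\omega\,\Pi_{i,\omega}.
\]
It commutes with $\Ad(H_i)$, vanishes on $\hf_i$, and converges to the semisimple part of $A$. Also, $\|e^{tD_i}\|\leqslant\sum_\omega\|\Pi_{i,\omega}\|$ is bounded, uniformly in $t\in\R$.

We claim that $D_i$ is a derivation of $\gf_i$. Take generalised eigenvectors of $A_i$ with eigenvalues $\alpha$ and $\alpha'$, in the clusters $\omega$ and $\omega'$. Since $A_i$ is a derivation, their bracket is either zero or a generalised eigenvector with eigenvalue $\alpha+\alpha'$. In the latter case, the choice of $\eta$ shows that $\alpha+\alpha'$ lies in the cluster $\omega+\omega'$. This proves the claim.

Next, we show that
\begin{equation}\label{new derivation}
D_i\notin\ad_i(\hf_i)\quad\text{for large }i.
\end{equation}
Suppose that $D_i=\ad_iZ_i$ with $Z_i\in\hf_i$ for infinitely many $i$. Then $\Kil_i(Z_i,Z_i)=\tr D_i^2$ is bounded. By \eqref{killing bound}, a subsequence of $Z_i$ converges to some $Z\in\hf$. Thus
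\[
\Kil(Y_0,Z)=\lim_i\tr(A_iD_i)=\tr A^2=\Kil(Y_0,Y_0)<0,
\]
which contradicts $Y_0\in\mf$.

{\bf Step 4: the stabiliser grows.} We remain in the case $\sfr\subset\hf$. The closure of $\{e^{tD_i}:t\in\R\}$ is a compact, bounded group of automorphisms of $\gf_i$, commuting with $\Ad(H_i)$. Average the adapted inner product over this group. The result is $\Ad(H_i)$-invariant and is equivalent to the adapted one, with bounded constants. Let $X_i'$ be $G_i/H_i$ with the induced Riemannian metric. By Proposition \ref{flat proposition}, it is a $(\kappa,1)$-model of $X_i$ with $\kappa$ bounded.

Since $X_i$ is simply connected, it is the quotient of the universal cover of $G_i$ by the connected subgroup with Lie algebra $\hf_i$. The automorphisms $e^{tD_i}$ integrate to this universal cover and fix that subgroup pointwise. So they induce a one-parameter group of isometries $\theta_t$ of $X_i'$ fixing $o$. As transformations of $X_i'$,
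\[
\theta_t\,(\exp U)\,\theta_t^{-1}=\exp(e^{tD_i}U),\quad U\in\gf_i.
\]
If $\theta_t=\exp tZ$ for some $Z\in\hf_i$, then effectiveness of the action gives $D_i=\ad_iZ$, contrary to \eqref{new derivation}. Hence the stabiliser of $o$ in the isometry group of $X_i'$ has larger dimension than $H_i$. Presenting $X_i'$ by the identity component of its isometry group, we have $c(X_i')<c(X_i)$. This is again a contradiction for large $i$, and the proof is complete.
\end{proof}

\subsection{Proof of the comparison theorem: simply connected case}

\begin{theorem}\label{covering theorem}
For every homogeneous geometry $X$ and all $0<r\leqslant R$,
\[
\Cov_X(R,r)\leqslant K\Big(\frac Rr\Big)^\nu e^{Kh(X)R}.
\]
\end{theorem}
\begin{proof}
We argue by induction on $c(X)$. The constant may increase at each step, but there are at most $n^3+1$ steps.

Write $\sigma=\sigma(X)$ and $h=h(X)$. If $\sigma R\leqslant1$ or $\sigma\leqslant K_0h$, the assertion follows from Proposition \ref{frequency proposition}. Otherwise, Theorem \ref{reduction theorem} gives a $(K_0,1/\sigma)$-model $X'$ of smaller complexity. Put
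\[
s=\max\{1/\sigma,\ r/(3K_0)\}\leqslant R.
\]
By \eqref{cov product} and Lemma \ref{model lemma} (ii),
\[
\Cov_X(R,r)\leqslant\Cov_{X'}(K_0R,s)\cdot\Cov_X(3K_0s,r).
\]
By the inductive hypothesis and Lemma \ref{model lemma} (i), the first factor is at most $K(R/s)^\nu e^{KhR}$. The second factor is at most $K(s/r)^\nu$. Indeed, it equals $1$ if $3K_0s=r$. If not, then $s=1/\sigma$ and Proposition \ref{frequency proposition} applies. Multiplying the two bounds completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{model theorem}]
We again use induction on $c(X)$. If $r\sigma\leqslant1$, apply Proposition \ref{flat proposition} to $(G,H,rE)$ and rescale. Suppose now that $1/\sigma<r$.

If $\sigma\leqslant K_0h(X)$, then $r\leqslant K_0/\sigma$. Proposition \ref{flat proposition}, rescaled, gives a $(K,1/\sigma)$-model with curvature bounded by $K\sigma^2\leqslant KK_0^2r^{-2}$. This is also a $(K,r)$-model.

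Otherwise, Theorem \ref{reduction theorem} gives a $(K_0,r)$-model $X'$ of smaller complexity, and $h(X')\leqslant K_0/r$ by Lemma \ref{model lemma} (i). Apply the inductive hypothesis to $X'$ at the scale $r/K_0$, and use Lemma \ref{model lemma} (iii).
\end{proof}

\subsection{Proof of the comparison theorem: general case}
The passage to quotients is a standard counting argument; compare \cite{Gui}. Let $\Mc=\Gamma\backslash X$ and $x\in\Mc$, and choose a lift $\tilde x\in X$. Let $w_r(y)$ be the number of lifts of $y\in\Mc$ in $B(\tilde x,r)$. Put
\[
b(s)=\#\{\gamma\in\Gamma:d(\tilde x,\gamma\tilde x)\leqslant s\}.
\]
The function $w_r$ vanishes outside $B(x,r)$ and has integral $V_X(r)$. By the triangle inequality,
\begin{equation}\label{multiplicity}
w_r\leqslant b(2r)\ \text{ on }\Mc,\qquad w_{R+s}\geqslant b(s)\ \text{ on }B(x,R).
\end{equation}
Integrating, we obtain
\begin{equation}\label{counting}
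V_X(r)\leqslant b(2r)V(x,r),\qquad b(s)V(x,R)\leqslant V_X(R+s).
\end{equation}

\begin{proof}[Proof of Theorem \ref{volume theorem}]
By \eqref{counting} with $s=2r$, and by \eqref{cov volume},
\[
\frac{V(x,R)}{V(x,r)}\leqslant\frac{V_X(R+2r)}{V_X(r)}\leqslant\Cov_X(3R,r).
\]
The assertion now follows from Theorem \ref{covering theorem}.
\end{proof}

\section{Proof of the spectral estimates}\label{sec-spectral}

In this section, $\Mc=\Gamma\backslash X$ is sub-Riemannian and $h=h(X)$. We first prove a uniform Poincar\'e inequality by the usual translation argument on groups. Lemma \ref{entropy lemma} controls the modular function, so unimodularity is not needed.

\subsection{The Poincar\'e inequality}

\begin{lemma}\label{poincare lemma}
For $x\in\Mc$, for $r>0$ with $rh\leqslant1$, and for smooth $u$,
\begin{equation}\label{poincare}
\inf_c\int_{B(x,r)}|u-c|^2\,dm\leqslant Kr^2\int_{B(x,9r)}|\nabla u|^2\,dm.
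\end{equation}
\end{lemma}
\begin{proof}
First let $u$ be a function on $X$, and regard $u$ and $|\nabla u|$ as functions on $G$. Use the left Haar measure which projects to $m$, and put $G_s=\{g:|g|\leqslant s\}$. For $g\in G_{2s}$, lift a geodesic from $o$ to $go$ to a curve $\gamma$ starting at the identity, with $\gamma^{-1}\dot\gamma\in E$. Then
\[
|u(yg)-u(y)|^2\leqslant2s\int_0^{|g|}|\nabla u|^2(y\gamma(t))\,dt,\quad y\in G.
\]
Right translation by $\gamma(t)$ changes the Haar measure by a factor $|\det\Ad\gamma(t)|^{\pm1}$. By Lemma \ref{entropy lemma}, this factor is at most $e^{4Nhs}$. Integrating over $y\in G_s$ and $g\in G_{2s}$ gives
\begin{align*}
\inf_c\int_{B(o,s)}|u-c|^2\,dm&\leqslant\frac1{V_X(s)}\int_{G_s}\int_{G_{2s}}|u(yg)-u(y)|^2\,dg\,dy\\
&\leqslant4s^2e^{4Nhs}\,\frac{V_X(2s)}{V_X(s)}\int_{B(o,3s)}|\nabla u|^2\,dm.
\end{align*}
By homogeneity, the same holds for balls with any centre.

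Now let $u$ be a function on $\Mc$. Apply this inequality to its lift, with centre $\tilde x$ and $s=3r$. By Theorem \ref{volume theorem} and \eqref{multiplicity},
\[
b(2r)\inf_c\int_{B(x,r)}|u-c|^2\,dm\leqslant Kr^2\,b(18r)\int_{B(x,9r)}|\nabla u|^2\,dm.
\]
Finally, \eqref{counting} gives $b(18r)/b(2r)\leqslant V_X(19r)/V_X(r)\leqslant K$.
\end{proof}

\subsection{Proof of the Weyl estimate}
We use the following theorem of Grigor'yan, Saloff-Coste and Sturm \cite{Gri,SC,Stu}; see also \cite[Section 2]{HSC}. The factor $9$ in the radius is immaterial, by Jerison's covering argument \cite{Jer}.

\begin{theorem}\label{heat theorem}
Consider a complete sub-Riemannian manifold with a smooth positive measure, and an operator $P$ as in Definition \ref{operator definition}. Let $r_0\in(0,\infty]$ and $D\geqslant1$. Suppose that for all $x$ and all finite $r\leqslant r_0$, we have $V(x,2r)\leqslant DV(x,r)$, and \eqref{poincare} holds with $D$ in place of $K$. Then, with $C$ depending only on $D$ and $\Lambda$,
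\begin{equation}\label{diagonal}
C^{-1}\leqslant p_t(x,x)V(x,\sqrt t)\leqslant C,\quad0<t\leqslant r_0^2.
\end{equation}
If $r_0=\infty$, then \eqref{gaussian} holds.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{weyl theorem}]
By Theorem \ref{volume theorem} and Lemma \ref{poincare lemma}, Theorem \ref{heat theorem} applies with $r_0=1/h$ and $D=K$. This gives \eqref{gaussian} when $h=0$. For $\lambda\geqslant h^2$, the upper bound on the spectral function follows from \eqref{diagonal} and $e(\lambda,x)\leqslant3p_{1/\lambda}(x,x)$.

For the lower bound, split the Laplace transform at $\lambda$:
\[
p_t(x,x)\leqslant e(\lambda,x)+e^{-t\lambda/2}p_{t/2}(x,x).
\]
By \eqref{diagonal} and doubling, there is $C_1=C_1(n,\Lambda)\geqslant1$ with $p_{t/2}(x,x)\leqslant C_1p_t(x,x)$ whenever $th^2\leqslant1$. Put $\beta=2\log(2C_1)\geqslant1$ and $t=\beta/\lambda$. If $\lambda\geqslant\beta h^2$, then
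\[
e(\lambda,x)\geqslant\frac12p_t(x,x)\geqslant\frac{C^{-1}}{V(x,\sqrt{\beta/\lambda})}\geqslant\frac{C^{-1}}{V(x,\lambda^{-1/2})},
\]
where the last step uses Theorem \ref{volume theorem}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{eigenvalue corollary}]
Here $h=0$, and $V(x,r)=V(r)$ does not depend on $x$. Let $\rho=\diam(\Mc)$. By Theorem \ref{weyl theorem},
\[
K^{-1}\frac{V(\rho)}{V(\lambda^{-1/2})}\leqslant N_P(\lambda)\leqslant K\frac{V(\rho)}{V(\lambda^{-1/2})},\quad\lambda>0.
\]
A minimising geodesic of length $\rho$ carries the centres of at least $\rho/(3r)$ disjoint balls of radius $r$. Hence $N_P(\lambda)\geqslant K^{-1}\rho\sqrt\lambda$, and so $\lambda_k\rho^2\leqslant Kk^2$.

Lemma \ref{poincare lemma} with $r=\rho$ gives $\lambda_1\rho^2\geqslant K^{-1}$. Therefore, by Theorem \ref{volume theorem},
\[
k\leqslant N_P(\lambda_k)\leqslant K\max\{1,\rho\sqrt{\lambda_k}\}^\nu\leqslant K(\rho\sqrt{\lambda_k})^\nu.\qedhere
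\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{singular value corollary}]
Let $f$ be the indicator function of $B=B(x,R)$. The squares of the singular values are the min-max values, on the form domain of $P$, of the quotient
\[
q(u)=\frac{\int_B|u|^2\,dm}{\|u\|_2^2+\|P^{\frac12}u\|_2^2}.
\]
Choose a maximal set $\{x_j\}\subset B$ with mutual distances greater than $r$. By doubling, it has at most $KV(R)/V(r)$ points, and no point lies in more than $K$ of the balls $B(x_j,9r)$. If $u$ has mean zero on every $B(x_j,r)$, then summing \eqref{poincare} gives $q(u)\leqslant Cr^2$. This proves the upper bound.

Next, choose such a maximal set in $B(x,R/2)$. It has at least $V(R/2)/V(r)\geqslant K^{-1}V(R)/V(r)$ points. The functions $u_j=(r/2-d(x_j,\cdot))_+$ have disjoint supports in $B$, and
\[
\|u_j\|_2^2\geqslant(r/4)^2V(r/4),\qquad\|P^{\frac12}u_j\|_2^2\leqslant\Lambda V(r/2).
\]
Since $r\leqslant1$, doubling gives $q\geqslant C^{-1}r^2$ on their span. This proves the lower bound.
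\end{proof}

\appendix

\section{Stability of semisimple subalgebras}\label{sec-stability}

In this appendix, we prove the lemma used in Step 2 of Theorem \ref{reduction theorem}. The argument is the classical one of Nijenhuis and Richardson \cite{NR}. We include it because we need equivariance.

\begin{lemma}\label{stability lemma}
Let $b$ be a Lie bracket on Euclidean $\R^N$, let $\sfr$ be a semisimple subalgebra, and let $J\subset O(N)$ be a group preserving $b$ and $\sfr$. For every Lie bracket $b'$ close enough to $b$, there is a homomorphism $\phi:(\sfr,b)\to(\R^N,b')$ which commutes with every element of $J$ that preserves $b'$. As $b'\to b$, the map $\phi$ tends to the inclusion $\iota$.
\end{lemma}
\begin{proof}
Let $\mathcal C^j=\mathrm{Hom}(\bigwedge^j\sfr,\R^N)$, and let $\partial$ be the Chevalley--Eilenberg differential for the adjoint action of $\sfr$ on $(\R^N,b)$. The group $J$ acts orthogonally on these spaces and commutes with $\partial$. For $\phi\in\mathcal C^1$, define $F(\phi,b')\in\mathcal C^2$ by
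\[
F(\phi,b')(x,y)=b'(\phi x,\phi y)-\phi\,b(x,y).
\]
Then $F(\iota,b)=0$, and the derivative in $\phi$ at this point is $\partial$.

Let $\Pi$ be the orthogonal projection of $\mathcal C^2$ onto $\partial\mathcal C^1$. By the implicit function theorem, for $b'$ near $b$ there is a unique small $\psi\in\mathcal C^1$, orthogonal to $\ker\partial$, with $\Pi F(\iota+\psi,b')=0$. Moreover, $\psi\to0$ as $b'\to b$. By uniqueness, $\phi=\iota+\psi$ is fixed by every element of $J$ preserving $b'$.

It remains to show that $F=F(\phi,b')$ vanishes. Define $\partial':\mathcal C^2\to\mathcal C^3$ by
\[
(\partial'\xi)(x,y,z)=\sum_{\rm cyclic}\Big(b'\big(\phi x,\xi(y,z)\big)-\xi\big(b(x,y),z\big)\Big).
\]
The Jacobi identities for $b$ and $b'$ give $\partial'F=0$. By Whitehead's second lemma, the kernel of $\partial$ in $\mathcal C^2$ is $\partial\mathcal C^1$, so $\partial$ is injective on $\ker\Pi$. Since $\partial'\to\partial$ as $b'\to b$, the map $\partial'$ is also injective on $\ker\Pi$ for $b'$ near $b$. As $F\in\ker\Pi$, we conclude that $F=0$.
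\end{proof}

\end{document}
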